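\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Ql}{Q_{\mathrm{lin}}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\zsv}{\zeta^{\mathrm{sv}}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}

\title{Ricci Flow at All Loop Orders: the Renormalization Group of Nonlinear Sigma Models in Euclidean Algebraic Quantum Field Theory}
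\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the renormalization group flow of the two-dimensional nonlinear Sigma model at all orders in perturbation theory. In a locally covariant Euclidean framework, over an arbitrary surface, the target metric evolves by a universal series of curvature polynomials. We prove that a series of this kind, deforming the Ricci flow, is the flow of the model in some scheme if and only if its resonance coefficients are given by an explicit family of Koba--Nielsen integrals. It follows that the second order term is that of the RG-2 flow and that the series terminates in no scheme. Moreover, in every scheme the coefficients up to $L$ loops generate all single-valued multiple zeta values of weight less than $L$, and this is optimal for each $L$.
\end{abstract}

\section{Introduction}

The Ricci flow entered geometry with Hamilton \cite{Ham} and field theory with Friedan \cite{Fri}. The latter met it while renormalizing the nonlinear Sigma model, the theory of maps from a surface into a Riemannian manifold $(M,g)$. There the Ricci tensor is only the first term of a series,
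\begin{equation}\label{eq:flow}
\partial_tg_{ab}=-2\hbar R_{ab}-2\hbar^2R_{acde}R_b{}^{cde}+\sum_{L\geq3}\hbar^L\beta_L(g)_{ab}\,,
\end{equation}
where $t$ is the logarithm of the length scale and $2\hbar$ is the parameter usually called $\alpha'$. The truncation at second order is known as the RG-2 flow. The survey \cite{GGI} lists a rigorous derivation of \eqref{eq:flow} among its open problems.

Carfora, Dappiaggi, Drago and Rinaldi \cite{CDDR} derived the first term within Euclidean algebraic quantum field theory. They expand the Lagrangian to second order in the fluctuation and read off the Ricci tensor from the scaling of a locally covariant Wick square. They also indicate, without carrying out the computation, that higher orders should be accessible. In Costello's formalism, Nguyen \cite{Ngu} proved that diffeomorphism covariance is free of anomalies at all orders and identified the one-loop flow; see also \cite{GW}. In the physics literature the series has been computed one term at a time, up to four loops for a general target \cite{Gra,JJM} and recently up to five loops for spheres \cite{HJLL}.

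Our aim is to determine the whole series. We first show that scaling acts on the metric, at all orders and on every surface, through a universal series $\beta$ of curvature polynomials (Theorem \ref{thm:exist}). This series can only be defined up to changes of scheme, that is, up to redefinitions of the metric by curvature polynomials and up to Lie derivatives. We construct a complete set of invariants for this equivalence. They are the analogues of the resonant coefficients in the Poincar\'e--Dulac normal form of a vector field. Our main result, Theorem \ref{thm:main}, gives all of them in closed form for the Sigma model, and thereby characterizes its flows among all deformations of the Ricci flow. We draw three conclusions, valid in every scheme.
\begin{itemize}
\item Up to a Lie derivative, the first two terms are those of \eqref{eq:flow} (Corollary \ref{cor:two}).
\item Infinitely many $\beta_L$ are non-zero (Corollary \ref{cor:infinite}).
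\item The ring generated over $\bbQ$ by the coefficients of $\beta_1,\dots,\beta_L$ contains all single-valued multiple zeta values of weight less than $L$. In a suitable scheme it is generated by them (Theorem \ref{thm:ring}).
\end{itemize}

The idea that beta functions encode tree level string amplitudes is an old one in physics \cite{KS,BNY}; see \cite{Tse,AW} for detailed accounts. What we add is a proof at all orders and for any number of legs, an off-shell form of the statement, and its converse. Nikolov \cite{Nik} argued that beta functions in two dimensions have multiple zeta values as coefficients. That closed string integrals expand in single-valued ones is proved in \cite{BD,SS,VZ}, and we use this for the optimality statement in Theorem \ref{thm:ring}. The tools of Section \ref{sec:lc} are adapted from known ones: Speer's analytic renormalization \cite{Spe,DZ}, the scaling definition of the renormalization group \cite{HW,BDF}, the anomalous master Ward identity \cite{BrD,FR}, and the method of contractible pairs \cite{BBH}.

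The plan is the following. The next subsection fixes the notation. Section \ref{sec:lc} constructs the interacting theory and its covariant flow. Section \ref{sec:rg} contains the main theorem and its applications. Appendix \ref{app:powers} collects facts on complex powers, and Appendix \ref{app:zeta} contains the arithmetic arguments.

\subsection{General Setting}

Let $(\Sigma,\gamma)$ be a Riemannian surface with area density $\mu_\gamma$. We work in a chart of the target, so that configurations are maps $X\in C^\infty(\Sigma;\bbR^D)$ and $g=\delta+h$. The free action is $\frac12\langle X,EX\rangle$ with $E:=-\frac1{4\pi}\mu_\gamma\Delta_\gamma$. The interaction has density
\begin{equation}\label{eq:lagr}
\mathcal L_{\mathbf u}:=\frac1{8\pi}\Big(h_{ab}(X)\gamma^{\alpha\beta}\partial_\alpha X^a\partial_\beta X^b+2\Phi(X)\,\mathrm{Scal}_\gamma\Big)\mu_\gamma+J_ac^a(X)\,,
\end{equation}
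and we call $\mathbf u=(h,\Phi,c)$ a \emph{coupling}. The dilaton $\Phi$ is included because renormalization on a curved surface can generate it. The last term keeps track of changes of chart: $J$ is an odd, density valued external source and $c$ is an odd vector field on $\bbR^D$. Coefficients are taken in an auxiliary Grassmann algebra and all functionals are even.

A \emph{parametrix} is a symmetric kernel $P$ such that $EP-\mathrm{Id}$ is smooth, and it is a \emph{Green function} if $EP=\mathrm{Id}$. In an isothermal chart $\gamma=e^\omega|dz|^2$, the kernel $P_0(z,w):=-\log|z-w|^2$ is a Green function. We write $d^2z$ for the Lebesgue measure, $\Delta$ for the flat Laplacian of $\bbR^D$, and
\[(\K w)_{ab}:=\partial_aw_b+\partial_bw_a\,.\]

\begin{definition}
A \emph{pattern} is a non-empty product of partial derivatives, of any order $\geq0$, of $h$, $\Phi$ and $c$, in which all indices but the free ones are contracted in pairs with $\delta$. Its \emph{degree} is the number of factors. Its \emph{weight} is the number of derivatives, minus the number of factors $c$, minus twice the number of factors $\Phi$. Two linear combinations of patterns are identified if they agree for all $D$.

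A \emph{curvature polynomial} is a real linear combination of contractions, with respect to $g$, of non-empty products of tensors $\nabla^j\mathrm{Riem}[g]$. Setting $g=\delta+h$ turns it into a series of patterns, whose term of lowest degree is its \emph{leading part}.
\end{definition}

No factor $\delta_{ab}$ or $g_{ab}$ carrying the free indices is allowed. Therefore composing such expressions never produces a coefficient depending on $D$.

\begin{remark}
All our results concern formal power series in $\hbar$ and in the couplings. For a general target one chooses a chart in which $g=\delta$ at the origin. The substitution $X=\nu\varphi$ then gives $h=O(\nu)$, and one recovers the expansion in $\nu$ of \cite{CDDR}, without truncation, around a constant map. In \cite{CDDR} the free theory is built on an arbitrary background map. We do not pursue that variant here, although the configuration $X$ is arbitrary and off shell throughout.
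\end{remark}

\section{The Locally Covariant Interacting Theory}\label{sec:lc}

In this section we construct the partition function and two vector fields on the space of couplings, which describe scaling and field redefinitions. We then show that suitable finite counterterms make the first one a geometric flow.

\subsection{The partition function}

A \emph{local functional} is a finite sum of terms $\int f\,O\,d^2z$. Here $f$ is a test function in an isothermal chart, and $O$ is a smooth function of $(X,\omega)$ times a monomial in $J$ and in derivatives of $X,\omega,J$. The \emph{order} of $O$ is the number of derivatives plus twice the number of factors $J$, so that \eqref{eq:lagr} has order two. We denote by $F^{(n)}$ the functional derivatives in $X$, and we set
\[
\{F,G\}:=\langle F^{(1)},PG^{(1)}\rangle\,,\qquad F\cdot_PG:=\sum_{n\geq0}\frac{\hbar^n}{n!}\langle F^{(n)},P^{\otimes n}G^{(n)}\rangle\,.
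\]
The product $\cdot_P$ is that of \cite{CDDR}. Since our functionals contain derivatives, it is a priori defined only for disjoint supports. We extend it by Speer's method.

Let $F(s_1,\dots,s_r)$ be a meromorphic germ with poles on hyperplanes through the origin. Define $\ev F$ as its mean over a small torus $|s_1|\ll\dots\ll|s_r|$, averaged over all orderings of the variables. The following properties are immediate.
\begin{enumerate}
\item[(e1)] A variable which occurs in no polar hyperplane may be set to zero.
\item[(e2)] $\ev$ is multiplicative on germs depending on disjoint sets of variables.
\item[(e3)] $\ev F$ depends only on the homogeneous component of degree zero of $F$.
\end{enumerate}

Let $d$ be the geodesic distance, and let $\vartheta$ be a symmetric cut-off, equal to one near the diagonal and supported where $d^2$ is smooth. Set
\[
P_s:=P+\vartheta\Big(\frac{1-d^{2s}}s+\log d^2\Big)\,,\qquad w_P:=P+\log d^2\,.
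\]
By Lemma \ref{lem:dist}, $w_P$ is smooth near the diagonal. Hence $P_s$ is as regular as we wish for large $\operatorname{Re}s$.

Given a graph $\Gamma$ with $n$ vertices and $r$ edges, let $\Gamma_s(V)$ be the following amplitude. Each vertex carries the local functional $V$. An edge $e$ with distinct ends contracts two functional derivatives with $\delta^{ab}P_{s_e}$, while an edge from a vertex to itself contracts them with $\delta^{ab}w_P$. By Lemmas \ref{lem:dist} and \ref{lem:powers} the amplitude is meromorphic in $s$. We define the \emph{partition function} and its logarithm by
\[
S(V):=\sum_\Gamma\frac{(-1)^n\hbar^{r-n}}{|\operatorname{Aut}\Gamma|}\ev\Gamma_s(V)\,,\qquad W(V):=-\hbar\log S(V)=\sum_{n\geq1}\frac1{n!}W_n(V,\dots,V)\,.
\]
By (e2), $W$ is a sum over connected graphs, in which the power of $\hbar$ is the number of loops. The map $W_1=\exp\frac\hbar2\langle w_P,\delta^2/\delta X^2\rangle$ is a bijection of local functionals. In particular the formal differentials $dW_V$ and $dS_V$ are injective.

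\begin{definition}
In a chart, a functional depending multilinearly on test functions $f_1,\dots,f_n$ is \emph{regular of order $m$} if, at each order in $\hbar$, it is a finite sum of terms
\[
\int\tau(y)\,a(z_1,\dots,z_n)\prod_if_i(z_i)\,d^2z_i\,,\qquad y:=(z_2-z_1,\dots,z_n-z_1)\,.
\]
Here $\tau$ is a distribution independent of $\omega,X,J$, which is homogeneous up to logarithms of some degree $2-2n-m'$. The function $a$ is a product, of total order $m-m'$, of factors $O(z_i)$ and of derivatives of the functions $\varrho(z_i,z_j)$ of Lemma \ref{lem:dist}.
\end{definition}

\begin{proposition}\label{prop:S}
The map $S$ does not depend on $\vartheta$, and it has the following properties.
\begin{enumerate}
\item[(i)] It is compatible with isometric open embeddings of surfaces. Replacing $P$ by $P+w$ composes it with $\exp\frac\hbar2\langle w,\delta^2/\delta X^2\rangle$.
\item[(ii)] $S(V+V')=S(V)\cdot_PS(V')$ if $V$ and $V'$ have disjoint supports.
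\item[(iii)] Trees are given by their unrenormalized amplitudes. If $C$ is affine in $X$, then $dW_V(C)=C-\{C,W(V)\}$.
\item[(iv)] In a small chart and for $P=P_0$, the functional $W_n(\int f_1O_1,\dots,\int f_nO_n)$ is regular of order $2+\sum_i(\operatorname{ord}O_i-2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Near a given configuration of vertices, an edge joining two distinct points contributes a smooth factor, holomorphic in a variable which occurs in no pole. By (e1) this factor can be replaced by $P$. This gives the independence of $\vartheta$ and, with (e2), property (ii). Covariance is manifest, and the rest of (i) follows from (e1) upon expanding each edge $P_s+w$.

The operator $P_s$ maps test densities to smooth functions, holomorphically for $\operatorname{Re}s>-1$. Integrating over leaves first and using (e1), we obtain (iii).

In the setting of (iv) we have $w_P=\varrho$ and $P_s=(1-|z-w|^{2s}e^{s\varrho})/s+\varrho$. Distribute the derivatives and expand the exponentials. By (e3) finitely many terms contribute. In each of them $\tau$ is obtained by applying $\ev$ to a meromorphic family of distributions, homogeneous of degree $-p+2\sum s_e$. Here $p$ counts the derivatives acting on powers of $|z-w|$, and the sum runs over some of the edges. The operator $(y\partial_y+\bar y\partial_{\bar y}+p)^j$ multiplies this family by $(2\sum s_e)^j$. By (e3) it annihilates $\tau$ for large $j$. Counting the remaining derivatives gives the order.
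\end{proof}

Property (i) says that $S$ is locally covariant and equivariant under changes of parametrix, as required of observables in \cite{CDDR}.

\begin{lemma}\label{lem:local}
Suppose that a functional is regular of order $m$, and that it vanishes whenever the $f_i$ can be split in two non-empty groups with disjoint supports. Then it equals $\int f_1\mathcal D\,d^2z$, where $\mathcal D$ is a linear combination of terms $\partial_y^\beta a\,\partial_y^\alpha(f_2\cdots f_n)|_{y=0}$ of total order $m$. The coefficients depend only on the distributions $\tau$.
\end{lemma}

\begin{proof}
The kernel is supported on the total diagonal. For fixed $z_1$ we therefore have $\sum_j\tau_ja_j=\sum_\alpha c_\alpha\partial^\alpha\delta(y)$. Rescale $y\to\varepsilon y$ and expand the $a_j$ in Taylor series at $y=0$. This gives an asymptotic expansion in powers of $\varepsilon$ and $\log\varepsilon$. Such expansions are unique. Hence the terms $\tau_j\,y^\beta\partial^\beta a_j/\beta!$ of degree $2-2n-p$ add up to $\sum_{|\alpha|=p}c_\alpha\partial^\alpha\delta$. Pairing with a fixed test function, equal to $y^\alpha$ near the origin, gives $c_\alpha$ in the stated form.
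\end{proof}

\subsection{Scaling and field redefinitions}

Let $W^t$ and $S^t$ be the maps associated with $e^{-2t}\gamma$ and with a fixed $P$. This makes sense because $E$ does not depend on $t$. Given an odd parameter $\epsilon$, define $F^\flat$ and the even derivation $\dd$ by
\[
F(X,J+\epsilon J')-F(X,J)=\langle J',F^\flat\rangle\,,\qquad\dd F:=\langle EX,F^\flat\rangle\,.
\]
A \emph{local vector field} is a series $Y(V)=\sum_{n\geq1}Y_n(V,\dots,V)/n!$, where $Y_n$ is multilinear and $Y_n(F_1,\dots,F_n)$ is a local functional supported in $\bigcap_i\operatorname{supp}F_i$.

\begin{proposition}\label{prop:BQ}
There exist unique local vector fields $B$ and $\epsilon Q$, locally covariant and independent of $P$, such that
\begin{equation}\label{eq:BQ}
dW_V(B(V))=-\frac d{dt}W^t(V)\Big|_{t=0}\,,\qquad dW_V(\epsilon Q(V))=\dd W(V)\,.
\end{equation}
The first identity holds for every parametrix, the second wherever $P$ is a Green function. On arguments $\int f_iO_i$ their components have the form given in Lemma \ref{lem:local}, with $m=2+\sum_i(\operatorname{ord}O_i-2)$.
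\end{proposition}

\begin{proof}
Write both equations as $dS_V(Y(V))=\mathsf DS(V)$, and work first in a chart with $P=P_0$. In both cases $\mathsf D$ obeys the Leibniz rule on the products in Proposition \ref{prop:S}(ii). For $\dd$ this holds because $EP$ vanishes off the diagonal.

Suppose that a local vector field $Y^{<n}$ solves the equation up to order $n-1$ in $V$. It is additive on functionals with disjoint supports. Hence the defect $\mathsf DS(V)-dS_V(Y^{<n}(V))$ obeys the same Leibniz rule. As the defect starts at order $n$, its $n$-linear part vanishes when the arguments split in two groups with disjoint supports. By Proposition \ref{prop:S}(iv) and the induction hypothesis, this part is regular of order $m$. By Lemma \ref{lem:local} it is local, and we define $Y_n$ by equating it to $-\hbar^{-1}W_1Y_n$.

Uniqueness follows from the injectivity of $dW_V$. The operator implementing a change $P\to P+w$ commutes with $d/dt$, and it commutes with $\dd$ if $Ew=0$. Thus $Y$ is independent of the chart and covariant. The global identities follow from the local ones by factorization and a partition of unity.
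\end{proof}

The field $B$ generates the renormalization group. The field $Q$ produces the redundant variations of $V$, whose insertion in $S$ vanishes when $EX=0$.

We now pass from functionals to couplings. Let $\XX^p$ be the space of vector fields $Y=\sum_{L\geq1}\hbar^L(Y_L^h,Y_L^\Phi,Y_L^c)$ on couplings whose components are series of patterns with the following properties.
\begin{itemize}
\item $Y_L^h,Y_L^\Phi,Y_L^c$ have weights $2L,\,2L-2,\,2L-1$ and degrees $p,\,p,\,p+1$ in $c$.
\item $\Phi$ occurs only in $Y^\Phi$, and at most linearly.
\item They are unchanged by $c\to c+\xi$, for every Killing field $\xi$ of $\delta$ with an odd coefficient.
\end{itemize}
The last condition means that $c$ enters only through $\K c$ and its derivatives. Finally, let $Q_0$ be the classical BRST field
\[
Q_0h=\Lie_c(\delta+h)\,,\qquad Q_0\Phi=c^a\partial_a\Phi\,,\qquad Q_0c=c^a\partial_ac\,.
\]
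The bracket of $Q_0$ with the shift $c\to c+\xi$ is the Euclidean motion generated by $\xi$, which commutes with every field built from patterns. Hence $\XX=\bigoplus_p\XX^p$ is a graded Lie algebra with differential $[Q_0,\cdot\,]$.

We say that a local functional \emph{has coupling $\mathbf u$} on an open set if its functional derivatives in $X$ and $J$ agree there with those of $\int\mathcal L_{\mathbf u}$.

\begin{proposition}\label{prop:couplings}
There are vector fields $B,Q$ on couplings, independent of $(\Sigma,\gamma)$ and of $D$, such that $B(V)$ and $\epsilon Q(V)$ have couplings $B(\mathbf u)$ and $\epsilon Q(\mathbf u)$ wherever $V$ has coupling $\mathbf u$. They satisfy
\[
B\in\XX^0\,,\qquad Q-Q_0\in\XX^1\,,\qquad[Q,Q]=0\,,\qquad[B,Q]=0\,,
\]
and the linear part of $B$ is $\hbar\Delta$.
\end{proposition}

\begin{proof}
\emph{Existence.} By locality it suffices to consider arguments $\int f_i\mathcal L_{\mathbf u_i}$ in the region where all $f_i=1$. The resulting density $\mathcal D$ has order two. At a given point choose a chart in which $\omega,\partial\omega,\partial^2\omega$ vanish. Covariance under rotations and reflections of this chart leaves only the structures $\gamma^{\alpha\beta}\partial_\alpha X^a\partial_\beta X^b$, $\Delta_\gamma X^a$, $\mathrm{Scal}_\gamma$ and $J_a$, with universal coefficients. The second reduces to the first by an integration by parts.

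The coefficients are series of patterns, because edges only contract indices. Factors $\partial\bar\partial\omega$ and $J$ are never contracted, and each has order two. This gives the stated dependence on $\Phi$ and $c$. The weights follow from invariance under $(X,J,V,\hbar)\to(\mu X,\mu J,\mu^2V,\mu^2\hbar)$. Since $w_P$ changes by $-2t$ under scaling, the linear part of $B$ is $\hbar\Delta$.

On a curved region a functional determines its coupling, up to a constant in $\Phi$. A combination of patterns which is always constant vanishes. Hence identities between local vector fields descend to couplings.

\emph{Brackets.} The map $W$ intertwines $\epsilon Q$ with $\dd$, and the derivations $\dd$ attached to two odd parameters commute. As $dW_V$ is injective, $[Q,Q]=0$. Differentiating $dW^t_V(\epsilon Q^t(V))=\dd W^t(V)$ at $t=0$ shows in the same way that $[B,Q]$ is, up to sign, the derivative of $Q^t$. On couplings $Q^t$ does not depend on $t$, because it is universal and $\mathcal L_{\mathbf u}$ is scale invariant.

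\emph{Order $\hbar^0$.} Trees do not depend on $t$, so $B=O(\hbar)$. Summing over rooted trees gives $dW_V(F)=F(X')+O(\hbar)$, where $X'=X-PV^{(1)}(X')$. Likewise $\dd W=\langle EX,V^\flat(X')\rangle+O(\hbar)$. Since $EX=EX'+V^{(1)}(X')$, we find $\epsilon Q(V)=\langle EX+V^{(1)},V^\flat\rangle+O(\hbar)$. On couplings this is $\epsilon Q_0$.

\emph{Killing fields.} Let $C=\int fJ_a\xi^a(X)$, with $f=1$ near $\operatorname{supp}V$, and write $W$ for $W(V)$. Terms quadratic in $C$ vanish, so $W(V+C)=W+C-\{C,W\}$. Differentiating in $t$ gives $B(V+C)=B(V)$.

Set $(F,G):=\langle F^\flat,G^{(1)}\rangle+\langle F^{(1)},G^\flat\rangle$. From $(\dd F)^{(1)}=\dd(F^{(1)})+EF^\flat$ we get
\begin{equation}\label{eq:cartan}
\dd W(V+C)=\big(\dd W-\{C,\dd W\}\big)+\big(\dd C-\{\dd C,W\}\big)+(C,W)\,.
\end{equation}
The first term is $dW_{V+C}(\epsilon Q(V))$. Where $f=1$, the operation $(C,\cdot)$ is an infinitesimal Euclidean motion of $X$ together with a linear substitution of $J$. The map $W$ commutes with both, so the third term is $dW_V((C,V))$.

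For the second term, let $A$ be the antisymmetric linear part of $\epsilon\xi$. An integration by parts shows that $N:=\dd C$ is supported in $\operatorname{supp}df$. It is at most quadratic, with $N^{(2)}=A(Ef-fE)$, and $W_1N=N$ because $\operatorname{tr}A=0$. In $S(V)\cdot_PN$ the double contraction involves $PN^{(2)}P=A(fP-Pf)$, which vanishes near $\operatorname{supp}V\times\operatorname{supp}V$. Hence $dW_V(N)=N-\{N,W\}$.

Thus \eqref{eq:cartan} gives $\epsilon Q(V+C)=\epsilon Q(V)+\dd C+(C,V)$. The last two terms are of order $\hbar^0$, so $Q-Q_0\in\XX^1$.
\end{proof}

\subsection{Covariance in the target}

The part of $Q_0$ which preserves the degree is the derivation $\Ql$, with $\Ql h=\K c$ and $\Ql\Phi=\Ql c=0$.

\begin{lemma}\label{lem:koszul}
Consider combinations of patterns in which $c$ enters only through $\K c$. If such a combination is $\Ql$-closed and of positive degree in $c$, it is $\Ql$ of another one. If it is closed, homogeneous and free of $c$, it is the leading part of a curvature polynomial, possibly with additional factors $\nabla^j\Phi$.
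\end{lemma}

\begin{proof}
The map $\Ql$ sends the span of the variables $\partial^\alpha h_{ab}$ onto the span of the $\partial^\alpha(\K c)_{ab}$. By Saint-Venant's theorem, a formal symmetric tensor is of the form $\K c$ exactly when its linearized curvature vanishes. So the kernel is spanned by the derivatives of the linearized curvature. Choose an $O(D)$-invariant complement. The algebra generated by all variables becomes the tensor product of an acyclic Koszul complex with the polynomials in $\partial^\alpha\mathrm{Riem}^{\mathrm{lin}}$ and $\partial^\alpha\Phi$.

Now pass to $O(D)$-equivariant tensors, which is an exact operation. By Weyl's theorems, for fixed degree and weight and for large $D$, these form the direct sum of the span of the patterns and of $\delta_{ab}$ times scalars. Both summands are preserved by $\Ql$, and the claim follows.
\end{proof}

For $Y\in\XX^0$ let $U=\exp Y$ be its formal time-one flow, and let $U^*=e^{\operatorname{ad}Y}$ be the pull-back of vector fields. These maps form a group. We call $U$ a \emph{covariant parametrization} if $U^*Q=Q_0$. In that case, if the coupling $U(h,\Phi,0)$ is assigned to the geometry $(g,\Phi)$, an infinitesimal change of chart modifies the interaction only by a redundant term.

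\begin{theorem}\label{thm:exist}
Covariant parametrizations exist. For each of them
\begin{equation}\label{eq:cov}
(U^*B)^h=\beta(g)+\Lie_wg\,,\qquad(U^*B)^\Phi=\beta^\Phi(g,\Phi)+\Lie_w\Phi\,.
\end{equation}
Here $\beta=\sum_{L\geq1}\hbar^L\beta_L$, where $\beta_L$ is a curvature polynomial of weight $2L$. The series $\beta^\Phi$ consists of scalar curvature polynomials affine in $\Phi$, and $w\in\XX^{-1}$ is a vector field depending on $h$.
\end{theorem}

\begin{proof}
Let $Y\in\XX^p$ be a $[Q_0,\cdot\,]$-cocycle of a fixed order in $\hbar$, with $p\in\{0,1\}$. Its part $Y'$ of lowest degree satisfies
\[
\Ql Y'^c=0\,,\qquad\Ql Y'^h=\pm\K Y'^c\,,\qquad\Ql Y'^\Phi=0\,.
\]
By Lemma \ref{lem:koszul}, after subtracting a coboundary we may assume $Y'^c=0$. Then $Y'^h$ and $Y'^\Phi$ are closed. If $p=1$ they are exact, and a second coboundary removes them. If $p=0$ they are the leading parts of curvature polynomials, which define a cocycle with vanishing $c$-component, and we subtract it. In both cases the lowest degree has increased.

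Iterating, we see that every cocycle in $\XX^1$ is a coboundary. There are finitely many independent curvature polynomials of each weight, so every cocycle in $\XX^0$ has the form $(\beta,\beta^\Phi,0)+[Q_0,w]$.

If $Q=Q_0+\hbar^LQ_L+O(\hbar^{L+1})$, then $[Q,Q]=0$ gives $[Q_0,Q_L]=0$. Hence $Q_L=[Q_0,Y_L]$, and the pull-back by $\exp(\hbar^LY_L)$ removes $Q_L$. Induction on $L$ yields $U$. Finally $[B,Q]=0$ shows that $U^*B$ is a cocycle, which gives \eqref{eq:cov}.
\end{proof}

\begin{definition}\label{def:rg}
A series $\beta$ of curvature polynomials is a \emph{renormalization group flow} of the Sigma model if the first equation in \eqref{eq:cov} holds for some covariant parametrization and some $w\in\XX^{-1}$. A \emph{change of scheme} is a transformation
\[
\beta\mapsto e^{\operatorname{ad}N}\beta+\Lie_vg\,,\qquad N=\sum_{L\geq1}\hbar^LN_L\,,\quad v=\sum_{L\geq1}\hbar^Lv_L\,,
\]
where $N_L$ and $v_L$ are curvature polynomials of weights $2L$ and $2L-1$.
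\end{definition}

Since $[Q_0,N]=0$, changes of scheme map renormalization group flows to renormalization group flows.

\section{Renormalization and the Ricci Flow at All Orders}\label{sec:rg}

We call $\beta=\sum_{L\geq1}\hbar^L\beta_L$ a \emph{deformed Ricci flow} if each $\beta_L$ is a symmetric curvature polynomial of weight $2L$, and the linear part of $\beta$ is $\hbar\Delta h$ modulo the image of $\K$. This forces $\beta_1=-2\Ric$. Every renormalization group flow is of this kind, because the linear part of $U$ commutes with $\Delta$. Our task is to recognize them in this class.

\paragraph{Resonance coefficients.}
Fix $n\geq2$ and vectors $k_i,e_i,\ell\in\bbC^D$, for $i\in[n]:=\{1,\dots,n\}$, with the $k_i$ linearly independent. All scalar products are bilinear. For $I\subset[n]$ set
\[
k_I:=\sum_{i\in I}k_i\,,\qquad\lambda_I:=\hbar\sum_{i\in I}k_i\cdot k_i\,,\qquad\sigma_I:=\sum_{i<j\in I}k_i\cdot k_j\,.
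\]
We call the vectors \emph{resonant} if
\begin{equation}\label{eq:resonant}
\sigma_{[n]}=0\,,\qquad\ell\cdot k_{[n]}=0\,,\qquad\sigma_I\neq0\quad\text{for }2\leq|I|<n\,.
\end{equation}
As $D$ is arbitrary, the scalar products obey no other constraint. Let $\mathbb F_n$ be the ring generated over $\bbQ$ by these scalar products and by the inverses of the $\sigma_I$ with $2\leq|I|<n$.

Introduce commuting variables $\eta_i$ with $\eta_i^2=0$, and put $\eta_I:=\prod_{i\in I}\eta_i$ and $\Psi_I:=\eta_Ie^{k_I\cdot X+\lambda_It}$. For tensors multiplying $\Psi_I$, we write $\equiv$ for equality modulo tensors $k_I\otimes\xi+\xi\otimes k_I$.

\begin{definition}
A \emph{wave} of a deformed Ricci flow $\beta$ is a pair $g=\delta+\sum_{I\neq\emptyset}h_I\Psi_I$, $v=\sum_{I\neq\emptyset}v_I\Psi_I$, with constant coefficients over $\bbC((\hbar))$, such that $h_{\{i\}}\equiv e_i\otimes e_i$ and
\begin{equation}\label{eq:wave}
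\beta(g)+\Lie_vg-\partial_tg=\mathcal O\,\Psi_{[n]}
\end{equation}
for some tensor $\mathcal O$. The \emph{resonance coefficient} is $\mathcal R_n(\beta):=\mathcal O(\ell,\ell)$.
\end{definition}

For $U\in\exp\XX^0$, the linear part of $U^h$ equals $\chi(\hbar\Delta)h$ modulo the image of $\K$, for a unique $\chi\in1+x\bbR[[x]]$. We call $\chi$ the \emph{leg series} of $U$, and we set
\[
\chi_n:=\frac{\chi(\lambda_{\{1\}})\cdots\chi(\lambda_{\{n\}})}{\chi(\lambda_{[n]})}\,.
\]
Leg series multiply under composition. Every $\chi$ arises from a change of scheme with $N=\sum_ja_j\hbar^{j+1}\Delta_g^j\Ric$.

\begin{lemma}\label{lem:wave}
Waves exist, and $\mathcal R_n(\beta)$ does not depend on the choice of wave. Moreover:
\begin{enumerate}
\item[(a)] The coefficient of $\hbar^L$ in $\mathcal R_n(\beta)$ is a polynomial over $\mathbb F_n$ in the coefficients of $\beta_2,\dots,\beta_L$. It is homogeneous of degree $L-1$ when $\beta_j$ is given degree $j-1$. If $\beta$ is a polynomial in $\hbar$, so is $\mathcal R_n(\beta)$.
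\item[(b)] A change of scheme multiplies $\mathcal R_n$ by $\chi_n$, where $\chi$ is the leg series of $\exp N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\hbar k_I\cdot k_I-\lambda_I=2\hbar\sigma_I$, the coefficient of $\Psi_I$ on the left of \eqref{eq:wave} is $\equiv2\hbar\sigma_Ih_I+j_I$. The source $j_I$ depends only on the coefficients attached to proper subsets of $I$, and it vanishes if $|I|=1$. Take $h_{\{i\}}=e_i\otimes e_i$, and $h_I=-j_I/(2\hbar\sigma_I)$ for $2\leq|I|<n$. In each case a unique $v_I$ cancels what remains. By induction $v_I$ and $j_I$ are divisible by $\hbar$. This proves existence, and (a) for this wave.

In any wave, for $I\neq[n]$, the coefficients attached to proper subsets of $I$ determine $h_I$ up to $\equiv$, and together with $h_I$ they determine $v_I$. The time dependent diffeomorphism $\mathrm{id}+\xi\Psi_I$ acts by
\[
g\mapsto g+\Lie_{\xi\Psi_I}g\,,\qquad v\mapsto v+[\xi\Psi_I,v]+\lambda_I\xi\Psi_I\,.
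\]
It preserves \eqref{eq:wave} with the same $\mathcal O$. It adds $k_I\otimes\xi+\xi\otimes k_I$ to $h_I$, and it affects only the sets containing $I$. So two waves can be made to agree for all $I\neq[n]$. Then $\mathcal O\equiv j_{[n]}$ for both, and $\ell\cdot k_{[n]}=0$ gives uniqueness.

For (b), let $U\in\exp\XX^0$, let $Y\in\XX^0$ and let $\tilde h=U^h(h)$. Then
\begin{equation}\label{eq:transport}
Y^h(\tilde h)-\partial_t\tilde h=dU^h_h\big((U^*Y)^h(h)-\partial_th\big)\,.
\end{equation}
If the left side is $\mathcal O\Psi_{[n]}$, the argument on the right is $\mathcal O'\Psi_{[n]}$ with $\mathcal O'\equiv\mathcal O/\chi(\lambda_{[n]})$. Also $h_{\{i\}}\equiv\tilde h_{\{i\}}/\chi(\lambda_{\{i\}})$. Rescaling the $\eta_i$ produces the factor $\chi_n$. For $U=\exp N$ a term $\Lie_vg$ can be carried along, since $U$ commutes with diffeomorphisms. Finally, a Lie derivative added to $\beta$ is absorbed in $v$.
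\end{proof}

By (a), for $L\geq2$ the term $\beta_L$ enters the coefficient of $\hbar^L$ through a linear map $\Lambda_n$. This map is defined over $\bbQ$ and does not depend on $\beta$.

Given a combination $T$ of patterns of degree $n$ in $h$, polarize it, insert the tensors $e_i\otimes e_i\,e^{k_i\cdot X}$, set $X=0$ and contract the free indices with $\ell$. We call the result the \emph{symbol} $\widehat T$, and we treat a factor $c$ similarly. Symbols are exactly the polynomials in the scalar products other than $\ell\cdot\ell$ which have the appropriate degrees and symmetry, and $\widehat T$ determines $T$. The operator $\K$ multiplies symbols by $2\ell\cdot k_{[n]}$, so it is injective. We denote by $\sigma$ the operator which multiplies them by $\sigma_{[n]}$. Both commute with $\Ql$. If a curvature polynomial has leading part $T$ of degree $n$, then $\Lambda_n$ maps it to $\widehat T$.

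\begin{lemma}\label{lem:division}
Let $T$ be the leading part, of degree $n\geq2$, of a symmetric curvature polynomial. Suppose that $\widehat T$ vanishes on resonant vectors. Then $T=\sigma N+\K v$, where $N$ and $v$ are zero or leading parts of degree $n$ of curvature polynomials.
\end{lemma}

\begin{proof}
The polynomial $\widehat T$ vanishes on the linear subspace $\sigma_{[n]}=\ell\cdot k_{[n]}=0$. After symmetrizing and taking homogeneous parts, we get $T=\sigma N+\K v$ for some combinations of patterns $N$ and $v$.

As $\Ql T=0$, the symbol of $\sigma\Ql N$ is divisible by $\ell\cdot k_{[n]}$. Hence $\Ql N=\K C$ for some $C$ linear in $c$, and $\Ql C=0$ by injectivity of $\K$. If $c$ is a Killing field, then $\K C=0$. If in addition $h$ has compact support, then so does $C$, because $n\geq2$; hence $C=0$. Thus $c$ enters $C$ only through $\K c$, and Lemma \ref{lem:koszul} gives $C=\Ql w$.

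Replace $N$ by $N-\K w$ and $v$ by $v+\sigma w$. Then $N$ is closed, so $v$ is closed too, and Lemma \ref{lem:koszul} applies to both.
\end{proof}

\begin{proposition}\label{prop:complete}
Let $L\geq2$, and let $T$ be a symmetric curvature polynomial of weight $2L$ whose linear part lies in the image of $\K$. If $\Lambda_n(T)=0$ for all $n\geq2$, then
\begin{equation}\label{eq:trivial}
T=[N,\beta_1]+\Lie_vg
\end{equation}
for curvature polynomials $N$ and $v$, where $N$ has no linear part. Consequently, two deformed Ricci flows with the same resonance coefficients differ by a change of scheme.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:wave}(b), all $\Lambda_n$ vanish on expressions of the form \eqref{eq:trivial}. It is therefore enough to match the leading part of $T$ by such an expression and to iterate. The process stops, since the leading part has degree at most $L$.

If the leading part is linear, it equals $\K v$ with $v$ closed, and we use Lemma \ref{lem:koszul}. Otherwise we apply Lemma \ref{lem:division}. If a curvature polynomial has leading part $N$, its bracket with $\beta_1$ starts with $2\sigma N+\K v'$, where $v'$ is again closed. This matches the term $\sigma N$, and a Lie derivative matches the rest.

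Now let two flows have the same resonance coefficients and agree below order $L$. Their difference at order $L$ satisfies the hypothesis. The change of scheme given by $\hbar^{L-1}N$ and $\hbar^Lv$ removes it, and it preserves all $\mathcal R_n$ because its leg series is $1$. We conclude by induction on $L$.
\end{proof}

\paragraph{The flow of the Sigma model.}
Write $z_{ij}:=z_i-z_j$. Let $\Omega_n(z)$ be the part which is linear in each of $\ell,e_1,\dots,e_n$ in
\begin{equation}\label{eq:Omega}
\exp\bigg(\sum_i\big(\ell\cdot e_i+z_i\,\ell\cdot k_i\big)-\hbar\sum_{i\neq j}\frac{e_i\cdot k_j}{z_{ij}}-\hbar\sum_{i<j}\frac{e_i\cdot e_j}{z_{ij}^2}\bigg)\,.
\end{equation}
For resonant vectors it is translation invariant and homogeneous of degree $1-n$. With $z_1=0$ and $z_2=1$, define the Koba--Nielsen integral
\begin{equation}\label{eq:KN}
\mathcal K_n:=2(-2\hbar)^{1-n}\int_{\bbC^{n-2}}\Omega_n(z)\,\Omega_n(\bar z)\prod_{i<j}|z_{ij}|^{2s_{ij}}\prod_{i=3}^n\frac{d^2z_i}\pi\,,\qquad s_{ij}=-\hbar\,k_i\cdot k_j\,.
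\end{equation}
It is continued analytically in the $s_{ij}$, as in Appendix \ref{app:powers}, and then expanded in $\hbar$. For null momenta and transverse traceless polarizations it is, up to normalization, the tree amplitude of $n+1$ gravitons of the closed bosonic string. We do not impose these conditions.

\begin{theorem}\label{thm:main}
A deformed Ricci flow $\beta$ is a renormalization group flow of the nonlinear Sigma model if and only if there exists $\chi\in1+x\bbR[[x]]$ such that
\begin{equation}\label{eq:main}
\mathcal R_n(\beta)=\chi_n\,\mathcal K_n\qquad\text{for all }n\geq2\,.
\end{equation}
Every $\chi$ occurs, in particular $\chi=1$. Any two renormalization group flows differ by a change of scheme.
\end{theorem}

\begin{proof}
By universality we may work on the flat plane with $P=P_0$, where $W_1$ is the identity. Let
\[
V_{\{i\}}:=\frac1{2\pi}\int f_i\,(e_i\cdot\partial X)(e_i\cdot\bar\partial X)\,e^{k_i\cdot X}d^2z\,.
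\]
Where $f_i=1$ this functional has coupling $h=e_i\otimes e_i\,e^{k_i\cdot X}$. We will complete $\sum_i\eta_iV_{\{i\}}$ to an interaction whose partition function scales exactly, except for its $\eta_{[n]}$-component.

\emph{Step 1: homogeneous products.} If the $f_i$ have pairwise disjoint supports, let $G_I$ be the $\cdot_P$-product of the functionals $-V_{\{i\}}/\hbar$ with $i\in I$. By Wick's theorem its kernel is
\[
\prod_{i<j\in I}|z_{ij}|^{2s_{ij}}\prod_{i\in I}e^{k_i\cdot X(z_i)}
\]
times a polynomial in $z_{ij}^{-1}$, $\bar z_{ij}^{-1}$, $\partial X(z_i)$ and $\bar\partial X(z_i)$. Treat the $s_{ij}$ as independent variables and continue by Lemma \ref{lem:powers}. Then restrict to $s_{ij}=-\hbar k_i\cdot k_j$ and expand in $\hbar$. By \eqref{eq:resonant} this defines $G_I$ for all test functions if $I\neq[n]$, and away from the total diagonal if $I=[n]$. For $I\neq[n]$, the functional $G_I$ is regular of order two. By uniqueness of analytic continuation,
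\begin{equation}\label{eq:Gfact}
G_{I'\sqcup I''}=G_{I'}\cdot_PG_{I''}
\end{equation}
whenever the two groups of test functions have disjoint supports.

\emph{Step 2: the interaction.} We claim that there are local functionals $V_I$, for $2\leq|I|<n$, such that $V:=\sum_{\emptyset\neq I\neq[n]}\eta_IV_I$ has the following property. The coefficient $S_I$ of $\eta_I$ in $S(V)$ equals $G_I$ for $I\neq[n]$, and $S_{[n]}=G_{[n]}$ away from the total diagonal.

Indeed $S_I=-V_I/\hbar+S'_I$, where $S'_I$ involves only smaller sets. Suppose that the test functions split in two groups $I',I''$ with disjoint supports. The local terms already constructed which involve both groups vanish. So $S'_I=S_{I'}\cdot_PS_{I''}=G_I$, by Proposition \ref{prop:S}(ii), induction and \eqref{eq:Gfact}. For $I\neq[n]$, Lemma \ref{lem:local} shows that $V_I:=\hbar(S'_I-G_I)$ is local. This proves the claim.

The density of $V_I$ is $e^{k_I\cdot X}$ times a differential polynomial of order two in the $f_i$ and in the derivatives of $X$, invariant under rotations and reflections. Thus, where all $f_i=1$, the functional $V$ has a coupling $\sum_I\eta_I\tilde h_Ie^{k_I\cdot X}$.

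\emph{Step 3: scaling.} For a functional $G$ of $(f,X)$, let $G^{(t)}$ be its value on $(f(e^t\cdot),X(e^t\cdot))$. Local functionals of order two, such as the $V_I$, are invariant under this operation. The map $z\mapsto e^{-t}z$ is an isometry from $e^{-2t}|dz|^2$ to $|dz|^2$, and it carries $P_0$ to $P_0-2t$. Under a constant shift $X\to X+x$, the functional $S_I$ is multiplied by $e^{k_I\cdot x}$. Hence Proposition \ref{prop:S}(i) gives
\[
S^t(V)_I=e^{-t\hbar k_I\cdot k_I}\,S_I^{(t)}\,.
\]
For $I\neq[n]$, homogeneity gives $G_I^{(t)}=e^{2t\hbar\sigma_I}G_I$, so $S^t(V)_I=e^{-t\lambda_I}S_I$. For $I=[n]$ we have $\hbar k_I\cdot k_I=\lambda_I$. The map $\eta_I\mapsto\lambda_I\eta_I$ is a derivation of the coefficient ring, and $dS_V(\eta_{[n]}F)=-\eta_{[n]}F/\hbar$. Comparing with \eqref{eq:BQ}, we obtain
\begin{equation}\label{eq:anomaly}
B(V)-\sum_I\lambda_I\eta_IV_I=\hbar\,\eta_{[n]}\frac d{dt}S_{[n]}^{(t)}\Big|_{t=0}\,.
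\end{equation}

\emph{Step 4: the residue.} Since $\sigma_{[n]}=0$, the kernel of $G_{[n]}$ is a sum of smooth functions times distributions on $\{y\neq0\}$ which are homogeneous of integer bidegree in $(y,\bar y)$. Integrate it over $|y|>r$ and expand, as $r\to0$, in powers of $r$ and $\log r$. The constant term is an extension of $G_{[n]}$ which is regular of order two. By Lemma \ref{lem:local} it differs from $S_{[n]}$ by a local functional of order two, which does not contribute to \eqref{eq:anomaly}. The operation $G\mapsto G^{(t)}$ replaces $r$ by $e^tr$. So the derivative in \eqref{eq:anomaly} is the coefficient of $\log r$. It comes from the terms of bidegree $(1-n,1-n)$ in the Taylor expansion of the integrand at $y=0$.

Evaluate on $X=\ell\,\theta$, where $\theta$ is a smooth function supported in the region where all $f_i=1$. The contractions are
\[
\langle e_i\cdot\partial X(z_i)\;k_j\cdot X(z_j)\rangle=-\hbar\,\frac{e_i\cdot k_j}{z_{ij}}\,,\qquad\langle e_i\cdot\partial X(z_i)\;e_j\cdot\partial X(z_j)\rangle=-\hbar\,\frac{e_i\cdot e_j}{z_{ij}^2}\,,
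\]
together with their antiholomorphic counterparts. The contraction of $\partial X$ with $\bar\partial X$ vanishes at distinct points. Since $\ell\cdot k_{[n]}=0$, the relevant terms are a constant multiple of $\partial\bar\partial\theta(z_1)$, which integrates to zero, and
\[
(-2\hbar)^{-n}\,\partial\theta\,\bar\partial\theta(z_1)\;\Omega_n(z)\Omega_n(\bar z)\prod_{i<j}|z_{ij}|^{2s_{ij}}\prod_{i=1}^n\frac{d^2z_i}\pi\,.
\]
Separating the overall scale $z_{21}$ gives $\int d^2z_{21}/(\pi|z_{21}|^2)$, which contributes $-2\log r$, times the integral in \eqref{eq:KN}. Up to a term independent of $\theta$, the right side of \eqref{eq:anomaly} is therefore $\eta_{[n]}\mathcal K_n\frac1{2\pi}\int\partial\theta\,\bar\partial\theta\,d^2z$. In terms of couplings, $\tilde h:=\sum_I\tilde h_I\Psi_I$ solves
\[
B^h(\tilde h)-\partial_t\tilde h=\mathcal O\,\Psi_{[n]}\,,\qquad\mathcal O(\ell,\ell)=\mathcal K_n\,.
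\]

\emph{Step 5: conclusion.} Let $\beta$, $U$, $w$ be as in \eqref{eq:cov}, and let $\chi$ be the leg series of $U$. Define $h$ by $U^h(h)=\tilde h$. By \eqref{eq:transport}, after rescaling the $\eta_i$, the pair $(\delta+h,w(h))$ is a wave of $\beta$, and \eqref{eq:main} holds.

By Lemma \ref{lem:wave}(b), changes of scheme turn this flow into flows realizing any prescribed $\chi$. By Proposition \ref{prop:complete}, every deformed Ricci flow obeying \eqref{eq:main} is obtained from one of these by a further change of scheme. This proves the converse and the last statement.
\end{proof}

\paragraph{Applications.}
For $n=2$ no integration is left in \eqref{eq:KN}. This case contains the Ricci flow of \cite{CDDR} and its first correction.

\begin{corollary}[\emph{RG-2 flow}]\label{cor:two}
Every renormalization group flow satisfies
\[
\beta_{ab}=-2\hbar R_{ab}-2\hbar^2R_{acde}R_b{}^{cde}+\kappa\hbar^2\nabla_a\nabla_bR+O(\hbar^3)
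\]
for some $\kappa\in\bbR$, where the term proportional to $\kappa$ is a Lie derivative. There is a scheme in which
\begin{equation}\label{eq:quadratic}
\beta_{ab}=-2\hbar R_{ab}-2\hbar^2R_{acde}R_b{}^{cde}+\tfrac12\hbar^3\nabla_aR_{cdef}\nabla_bR^{cdef}+\dots\,,
\end{equation}
where the omitted terms, at all loop orders, are at least cubic in the curvature.
\end{corollary}

\begin{proof}
For resonant vectors with $n=2$ put
\[
a=e_1\cdot k_2\,,\quad b=e_2\cdot k_1\,,\quad q=\ell\cdot k_1=-\ell\cdot k_2\,,\quad p=b\,\ell\cdot e_1-a\,\ell\cdot e_2-q\,e_1\cdot e_2\,.
\]
Then $\Omega_2=\hbar(p-\hbar qab)/z_{12}$, and
\[
\mathcal K_2=-\hbar p^2+2\hbar^2pqab-\hbar^3(qab)^2\,.
\]
The linearized curvature of $e\otimes e\,e^{k\cdot X}$ is $-\frac12F_{ab}F_{cd}\,e^{k\cdot X}$, where $F_{ab}=k_ae_b-k_be_a$. Since $k_1\cdot k_2=0$, we have $F_{1\,cd}F_2^{cd}=-2ab$ and $\ell^aF_{1\,ac}\,\ell_bF_2^{bc}=qp$. Thus the leading parts of $R_{acde}R_b{}^{cde}$ and of $\nabla_aR_{cdef}\nabla_bR^{cdef}$ have symbols $-pqab$ and $-2(qab)^2$. Hence the three terms displayed in \eqref{eq:quadratic} reproduce $\mathcal K_2$ at all orders $L\geq2$.

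Subtracting Lie derivatives, we can remove the linear part of each $\beta_L$ with $L\geq2$. For $L=2$ the term subtracted is a multiple of $\nabla_a\nabla_bR$. The coefficient of $\hbar^L$ in $\mathcal R_2$ is then the symbol of the quadratic part of $\beta_L$. As $\chi_2=1+O(\hbar^2)$, Lemma \ref{lem:division} applies to $(\beta_2)_{ab}+2R_{acde}R_b{}^{cde}$. There $N$ and $v$ would be quadratic in the curvature and of weights two and three, so they vanish. This proves the first claim.

For the second, take $\chi=1$. At each order, Lemma \ref{lem:division} applies to the quadratic part of the difference from \eqref{eq:quadratic}. We remove it as in the proof of Proposition \ref{prop:complete}.
\end{proof}

With $\alpha'=2\hbar$, the second coefficient in \eqref{eq:quadratic} is that of \cite{Fri}. The third agrees with the coefficient of the same tensor in the three-loop computation \cite{Gra}.

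For the remaining applications we choose $k_i\cdot k_i=e_i\cdot e_j=\ell\cdot k_i=0$ and $\ell\cdot e_i=\delta_{i1}$. We take $e_i\cdot k_j=a_{ij}\in\bbQ$ for $j<i$, with $a_{21}=1$, and $e_i\cdot k_j=0$ for $j\geq i$. Then $\chi_n=1$, so that every renormalization group flow satisfies
\begin{equation}\label{eq:I}
\mathcal R_n(\beta)=2\Big(-\frac\hbar2\Big)^{n-1}\mathcal I(a,s)\,,\qquad\mathcal I(a,s):=\int\prod_{i<j}|z_{ij}|^{2s_{ij}}\prod_{i=3}^n\bigg|\sum_{j<i}\frac{a_{ij}}{z_{ij}}\bigg|^2\frac{d^2z_i}\pi\,.
\end{equation}
Here the $s_{ij}$ other than $s_{12}$ are independent variables.

\begin{corollary}\label{cor:infinite}
Every renormalization group flow has infinitely many non-zero terms.
\end{corollary}

\begin{proof}
For $n=3$, $a_{31}=1$ and $a_{32}=0$, the integral $\mathcal I$ is the complex beta integral
\[
\frac{\Gamma(s_{13})\Gamma(1+s_{23})\Gamma(-s_{13}-s_{23})}{\Gamma(1-s_{13})\Gamma(-s_{23})\Gamma(1+s_{13}+s_{23})}\,.
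\]
If $s_{13}/s_{23}$ is irrational, it has infinitely many poles as a function of $\hbar$. So $\mathcal R_3(\beta)$ is not a polynomial in $\hbar$, and by Lemma \ref{lem:wave}(a) neither is $\beta$.
\end{proof}

Finally we determine which numbers are unavoidable in the flow. Expand each $\beta_j$ in a basis of contractions, and let $A_L(\beta)\subset\bbR$ be the $\bbQ$-algebra generated by the coefficients of $\beta_1,\dots,\beta_L$. Linear relations among contractions are rational, so the choice of basis is immaterial. Let $\ZZ_m$ be the $\bbQ$-span of the single-valued multiple zeta values of weight at most $m$, whose definition is recalled in Appendix \ref{app:zeta}.

\begin{theorem}\label{thm:ring}
\begin{enumerate}
\item[(a)] For every renormalization group flow $\beta$ and every $L$, we have $A_L(\beta)\supset\ZZ_{L-1}$.
\item[(b)] There is a renormalization group flow such that, for every $L$, the coefficients of $\beta_L$ lie in $\ZZ_{L-1}$.
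\end{enumerate}
Hence the smallest $\bbQ$-algebra over which the $L$-loop flow can be defined is exactly $\bbQ[\ZZ_{L-1}]$.
\end{theorem}

The proof is given in Appendix \ref{app:zeta}.

\begin{remark}
This algebra is $\bbQ$ up to three loops and $\bbQ[\zeta(3)]$ at four and five loops. It contains $\zeta(2j+1)$ from $2j+2$ loops onwards. Since $\zeta(3)$ is irrational, no scheme is rational through four loops. For comparison, the five-loop beta function of the sphere in minimal subtraction contains $\zeta(3)$ and $\pi^4$ \cite{HJLL}; in the scheme of (b) only $\zeta(3)$ occurs at this order. Schemes are always meant in the sense of Definition \ref{def:rg}, and we do not prove a comparison theorem with dimensional regularization.
\end{remark}

\appendix

\section{Geodesic distance and complex powers}\label{app:powers}

\begin{lemma}\label{lem:dist}
In an isothermal chart and near the diagonal, $d(z,w)^2=|z-w|^2e^{\varrho(z,w)}$ with $\varrho$ smooth. On the diagonal, a derivative of $\varrho$ of order $j$ is a universal differential polynomial in $\omega$ with $j$ derivatives in each term.
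\end{lemma}

\begin{proof}
Fix $w$ and put $\zeta=z-w$. The function $\mathsf q=d^2$ satisfies $\partial\mathsf q\,\bar\partial\mathsf q=e^{\omega(z)}\mathsf q$ and $\mathsf q=e^{\omega(w)}\zeta\bar\zeta+O(|\zeta|^3)$. In degree $j\geq3$ this equation expresses $(j-1)\mathsf q_j$ through lower Taylor terms, so its formal solution is unique. The ansatz $\mathsf q=\zeta\bar\zeta e^\varrho$ turns it into
\[
\varrho+\log(1+\zeta\partial\varrho)+\log(1+\bar\zeta\bar\partial\varrho)=\omega(z)\,.
\]
This determines $(1+j)\varrho_j$ recursively, in the stated form. By Borel's lemma, $d^2$ is $|\zeta|^2$ times a smooth positive function, plus a function flat on the diagonal. The latter stays smooth after division by $|\zeta|^2$.
\end{proof}

\begin{lemma}\label{lem:powers}
Let $e$ run over a finite family of pairs $\{i,j\}\subset[n]$, let $z_e=z_{ij}$, and let $p_e,q_e\in\mathbb Z$. Then $\prod_e|z_e|^{2s_e}z_e^{-p_e}\bar z_e^{-q_e}$ extends from large $\operatorname{Re}s_e$ to a meromorphic family of homogeneous distributions. Near a given configuration and near $s=0$, its poles lie on hyperplanes $s_I:=\sum_{e\subset I}s_e=0$, where $I$ is a set of coinciding points containing at least one pair of the family.
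\end{lemma}

\begin{proof}
Blow up the diagonals in order of increasing dimension. Their preimage is a normal crossing divisor, with components labelled by subsets $I$ and with local equations $u_I=0$. Locally $z_e$ is a unit times the product of the $u_I$ with $I\supset e$. The integrand becomes a smooth function, entire in $s$, times a tensor product of distributions $|u_I|^{2s_I}u_I^{-p}\bar u_I^{-q}$. Each of these is meromorphic, with at most a simple pole at $s_I=0$. If $I$ contains no pair, the factor is smooth. Now push forward.
\end{proof}

Let $\Omega,\Omega'$ be translation invariant rational functions of $z_1,\dots,z_n$, homogeneous of degree $1-n$, with poles only on the diagonals. For $\sum_{i<j}s_{ij}=0$, $z_1=0$ and $z_2=1$, set
\[
\langle\Omega,\Omega'\rangle:=\int\Omega(z)\,\Omega'(\bar z)\prod_{i<j}|z_{ij}|^{2s_{ij}}\prod_{i=3}^n\frac{d^2z_i}\pi\,.
\]
The same blow-ups, performed on $\mathbb P^{n-2}=\{y\neq0\}/\bbC^\times$, give the compact moduli space $\overline{\mathcal M}_{0,n+1}$. We continue the integrand chart by chart as above, and we pair it with the constant function. The result is a meromorphic germ with simple poles along $s_I=0$, for $2\leq|I|<n$. At most $n-2$ divisors meet at a point, so its homogeneous components have degree at least $2-n$.

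Put $\nabla_i:=\partial_i+\sum_{j\neq i}s_{ij}/z_{ij}$. If $\Xi$ is a function of the same kind, of degree $2-n$, then
\begin{equation}\label{eq:stokes}
\langle\nabla_i\Xi,\Omega'\rangle=0\,,
\end{equation}
and likewise in the second argument. For $i\geq3$ this is Stokes' theorem, which commutes with the continuation. The other cases reduce to this one, because $\sum_i\nabla_i\Xi=0$ and, by Euler's identity, $\nabla_2\Xi=-\sum_{i\geq3}\nabla_i(z_i\Xi)$ at $z_1=0$, $z_2=1$.

\section{Single-valued multiple zeta values}\label{app:zeta}

We recall the results of Brown \cite{Br1,Br2} which we need. There is a group-like series $\LL(z)=\sum_w\LL_w(z)\,w$, indexed by words in two letters $x_0,x_1$, whose coefficients are single-valued and real analytic on $\bbC\setminus\{0,1\}$. They grow at most like a power of the logarithm at $0,1,\infty$, and
\begin{equation}\label{eq:asym}
\LL(z)=|z|^{2x_0}+O(|z|^{1/2})\quad(z\to0)\,,\qquad\LL(z)=|1-z|^{2x_1}Z+O(|1-z|^{1/2})\quad(z\to1)\,,
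\end{equation}
\begin{equation}\label{eq:KZ}
\partial\LL=\Big(\frac{x_0}z+\frac{x_1}{z-1}\Big)\LL\,,\qquad\bar\partial\LL=\LL\Big(\frac{x_0}{\bar z}+\frac{Z^{-1}x_1Z}{\bar z-1}\Big)\,.
\end{equation}
The coefficient $\zsv(w)$ of $w$ in $Z$ is a \emph{single-valued multiple zeta value} of weight $|w|$. We extend $\LL_w$ and $\zsv(w)$ linearly in $w$. One has $\ZZ_0=\ZZ_1=\bbQ$ and $\ZZ_i\ZZ_j\subset\ZZ_{i+j}$. By \cite[Thm.~1.1]{Br2}, a value of even weight is a rational polynomial in values of smaller odd weight.

\paragraph{Proof of Theorem \ref{thm:ring}(a).}
Write $A=A_L(\beta)$. By \eqref{eq:I} and Lemma \ref{lem:wave}(a), the homogeneous components $\mathcal I_m$ of $\mathcal I(a,s)$ satisfy
\begin{equation}\label{eq:inA}
\mathcal I_m\in A\otimes\bbQ(s)\qquad\text{whenever }n-1+m\leq L\,.
\end{equation}
We extract zeta values from these integrals by solving Poisson equations, in the spirit of Schnetz's graphical functions \cite{Sch}.

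\emph{Step 1: integral operators.} For $a,b\in\{0,1\}$ let $a'=1-a$ and $\rho_{ab}(w)=2\operatorname{Re}\frac1{(w-a)(\bar w-b)}$. Define
\begin{align*}
\kappa_a(z,w)&=2\operatorname{Re}\Big[\Big(\frac1{z-w}-\frac1{a'-w}\Big)\frac1{\bar w-a}\Big]\,,\qquad\kappa_{01}(z,w)=\kappa_{10}(z,w)=\rho_{01}(w)\log\Big|\frac{w-z}w\Big|^2\,,\\
\kappa_{aa}(z,w)&=\rho_{aa}(w)\log\Big|\frac{w-z}{(z-a)(w-a')}\Big|^2+\rho_{01}(w)\log|z-a|^2\,.
\end{align*}
Let $K_a$ and $K_{ab}$ be the corresponding operators $F\mapsto\int\kappa(z,w)F(w)\,d^2w/\pi$. With $\mathsf l(z)=1+\big|\log|z|\big|+\big|\log|1-z|\big|$, each kernel satisfies
\begin{equation}\label{eq:kernel}
\int|\kappa(z,w)|\,\mathsf l(w)^p\,d^2w\leq C_p\,\mathsf l(z)^{p+2}\,.
\end{equation}
To see this, decompose the plane into dyadic annuli around $0,1,\infty$ and a compact remainder. The singularity at $w=z$ is integrable. The remainder, and each of the $O(\mathsf l(z))$ annuli which are not closer to their centre than $z$ is, contribute $O(\mathsf l(z)^{p+1})$. The contributions of the other annuli decay geometrically, because each kernel is $O(|w|^{-3})$ at infinity and has, up to logarithms, at most simple poles at $0$ and $1$.

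On $\bbC\setminus\{0,1\}$ we have
\begin{equation}\label{eq:poisson}
\partial\bar\partial K_aF=\frac{\bar\partial F}{z-a}+\frac{\partial F}{\bar z-a}\,,\qquad\partial\bar\partial K_{ab}F=\rho_{ab}F\,.
\end{equation}
We define \emph{admissible functions} $F$, each with a label $u\in\bbQ\langle x_0,x_1\rangle$, recursively. The function $1$ has the empty word as label, and $\log|z-a|^2$ has label $x_a$. If $F$ has label $u$, then $K_{ab}F$ has label $x_aux_b+x_bux_a$. If moreover $u$ has positive length, then $K_aF$ has label $x_au+ux_a$.

\emph{Step 2: asymptotic coefficients lie in $A$.} Let $F$ be admissible, with a label of length $m\leq L-1$. Suppose that $F=\sum_jc_{a,j}\log^j|z-a|^2+O(|z-a|^{1/2})$ at $a=0,1$. We claim that all $c_{a,j}$ lie in $A$. For small $s,s'>0$ consider
\begin{align*}
M(s,s')&:=\int F(z)\,|z|^{2s}|1-z|^{2s'}\Big|\frac1z-\frac1{z-1}\Big|^2\frac{d^2z}\pi\\
&=\sum_j(-1)^jj!\Big(\frac{c_{0,j}}{s^{j+1}}+\frac{c_{1,j}}{s'^{\,j+1}}\Big)+\text{a function holomorphic at }0\,.
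\end{align*}
Put $z_3=z$, and call $z_4,\dots,z_n$ the successive integration variables in $F$. By \eqref{eq:kernel} the multiple integral converges absolutely. Each term of its integrand contains $r$ logarithms $\log|z_{ij}|^2$, where $r+n-3=m$. By polarization, the rational factor attached to $z_i$ is a rational combination of squares $|\sum_{j<i}a_{ij}/z_{ij}|^2$. Turning on all exponents $s_{ij}$, we obtain a germ $\widetilde M$ which is a rational combination of $r$-th derivatives of integrals $\mathcal I(a,s)$. Its components of degree $\leq-1$ come from $\mathcal I_{m'}$ with $m'\leq r-1$. As $n-1+m'\leq m+1\leq L$, they lie in $A\otimes\bbQ(s)$ by \eqref{eq:inA}.

It remains to check that $M$ is the restriction of $\widetilde M$ to the plane where $s_{13}=s$, $s_{23}=s'$ and the other independent exponents vanish. The forms $\bigwedge_i dz_i/z_{i\,j(i)}$ with $j(i)<i$ are logarithmic. So, in a chart of $\overline{\mathcal M}_{0,n+1}$, the integrand is a non-vanishing factor, times $\prod_I|u_I|^{2s_I-2}$, times a polynomial in the $\log|u_I|$ whose coefficients are real analytic and independent of the exponents. Absolute convergence at a point of the plane forces these coefficients to vanish on each divisor for which $s_I\leq0$ at that point. The integral over the chart then converges as long as $\operatorname{Re}s_I>-\frac12$ for these divisors and $\operatorname{Re}s_I>0$ for the others. Hence $\widetilde M$ is holomorphic near the point and equals $M$ there. In particular no polar hyperplane contains the plane. So the components of $M$ of negative degree have coefficients in $A$, which is the claim.

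\emph{Step 3: the labels.} Let $\tilde w$ be the reverse of the word $w$, and let $[w]:=w+\tilde w$. The span of the labels contains every $[w]$. This is the two-letter case of a theorem of Cohn \cite{Cohn}, and we include the argument. It is clear for $|w|\leq2$. By induction on the length, modulo the span we have
\[
[x_av]=-[vx_a]\,,\qquad[x_avx_b]=-[x_bvx_a]\,.
\]
So a cyclic shift and the exchange of the first and last letters both act by $-1$. These generate the symmetric group, and all transpositions are conjugate, so every transposition acts by $-1$. For $|w|\geq3$ some letter is repeated. Hence $[w]=-[w]$ modulo the span.

\emph{Step 4: induction on the weight.} Let $2\leq m\leq L-1$ and assume $\ZZ_{m-1}\subset A$. We show that every admissible $F$ with a label $u$ of length at most $m$ has the form
\begin{equation}\label{eq:shape}
F=\LL_u+\sum_{|v|<|u|}c_v\LL_v\,,\qquad c_v\in A\,.
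\end{equation}
This is clear in length at most one. By \eqref{eq:KZ}, for $|v|\leq m-2$,
\[
\partial\bar\partial\LL_{x_avx_b}=\frac{\LL_v}{(z-a)(\bar z-b)}+\dots\,,
\]
where the dots are an $A$-combination of terms of the same kind with shorter words. Suppose that $F$ is obtained by one of our operators from a function of the form \eqref{eq:shape}. By triangularity, \eqref{eq:poisson} has a solution $F_0$ of the form \eqref{eq:shape}, with the label of $F$. The difference is harmonic and of at most polylogarithmic growth. Therefore
\[
F-F_0=c+c'\log|z|^2+c''\log|1-z|^2\,.
\]
In particular Step 2 applies to $F$. By \eqref{eq:asym} the asymptotic coefficients of $F_0$ at $0$ lie in $A$, so $c,c'\in A$. At $1$, the coefficient of $\log|1-z|^2$ in $\LL_v$ lies in $\ZZ_{|v|-1}\subset A$, so $c''\in A$. This proves \eqref{eq:shape}.

Take now the constant term of \eqref{eq:shape} at $z=1$. Step 2 gives $\zsv(u)\in A$ for all labels of length $m$. By Step 3, $\zsv(w)+\zsv(\tilde w)\in A$ for $|w|=m$. Since $Z$ is group-like, $\zsv(w)+(-1)^m\zsv(\tilde w)$ is a sum of products of values of lower weight. For odd $m$ we conclude that $\zsv(w)\in A$. For even $m$ this holds by Brown's theorem quoted above. Hence $\ZZ_m\subset A$. \qed

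\paragraph{Proof of Theorem \ref{thm:ring}(b).}
We use the following result of Brown and Dupont \cite[Thms.~1.2 and 1.3]{BD}; see also \cite{SS}. If $\Omega,\Omega'$ define logarithmic top forms on $\mathcal M_{0,n+1}$ over $\bbQ$, then
\begin{equation}\label{eq:BD}
\text{the component of degree $m$ of }\langle\Omega,\Omega'\rangle\text{ lies in }\ZZ_{m+n-2}\otimes\bbQ(s)\,.
\end{equation}
It is stated there with one of the two forms of Parke--Taylor type, and such forms span.

Statement \eqref{eq:BD} extends to all $\Omega,\Omega'$ with rational coefficients. Indeed, by the Arnold--Brieskorn theorem, any algebraic top form is logarithmic up to an exact form. By \eqref{eq:stokes}, an exact form can be traded for a form whose coefficients are linear in $s$. After $j$ repetitions the remainder affects only components of degree at least $j+2-n$.

Next we remove double poles, by an integration by parts known from the study of string correlators \cite{HTZ}. Up to a polynomial in the scalar products, each term of $\Omega_n$ is
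\[
\hbar^{n-1+\varepsilon-p}\,\Omega\,,\qquad\Omega=z_{a1}^{\,\varepsilon}\prod_{\{i,j\}\in\mathsf G}z_{ij}^{-1}\,,\qquad\varepsilon\in\{0,1\}\,,
\]
where $p$ is the number of factors $e_i\cdot e_j$. The multigraph $\mathsf G$ on $[n]$ has at least $p$ double edges. Each vertex $i$ supplies, through $e_i$, at most one edge incident to it. So every component of $\mathsf G$ has at most one cycle.

Suppose that there are more than $\varepsilon$ double edges. Deleting a double edge splits its component in two trees. Among all trees obtained in this way choose one, $\mathsf T$, which contains neither $a$ nor $1$ if $\varepsilon=1$. This is possible, since in that case there are at least four disjoint ones. Let $\{i,j\}$ be its double edge, with $i\in\mathsf T$. Translating all vertices of $\mathsf T$ affects only the factor $z_{ij}^{-2}$, so
\[
\sum_{l\in\mathsf T}\nabla_l(z_{ij}\Omega)=-\Omega+z_{ij}\Omega\sum_{l\in\mathsf T,\,l'\notin\mathsf T}\frac{s_{ll'}}{z_{ll'}}\,.
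\]
By \eqref{eq:stokes} we may replace $\Omega$ by the last sum, and we gain a factor $\hbar$. In each new term every component still has at most one cycle, and the other double edges survive. Repeating the operation, we replace $\Omega_n$ by an expression divisible by $\hbar^{n-1}$. By \eqref{eq:KN} and \eqref{eq:BD}, the coefficient of $\hbar^L$ in $\mathcal K_n$ therefore lies in $\ZZ_{L-1}\otimes\mathbb F_n$.

Now let $\beta$ be a renormalization group flow with $\chi=1$, and let $L\geq2$. Assume that $\beta_j$ has coefficients in $\ZZ_{j-1}$ for all $j<L$. By Theorem \ref{thm:main} and Lemma \ref{lem:wave}(a), $\Lambda_n(\beta_L)\in\ZZ_{L-1}\otimes\mathbb F_n$ for all $n$. Choose a $\bbQ$-linear projection $\Pi\colon\bbR\to\ZZ_{L-1}$ and apply it to coefficients. Since $\Lambda_n$ is defined over $\bbQ$, we get $\Lambda_n(\beta_L-\Pi\beta_L)=0$ for all $n$. By Proposition \ref{prop:complete}, a change of scheme with leg series $1$ replaces $\beta_L$ by $\Pi\beta_L$ and leaves the lower orders unchanged. These changes converge $\hbar$-adically as $L\to\infty$. \qed

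\begin{thebibliography}{99}\small
\bibitem{AW} A. Ahmadain, A. C. Wall, \emph{Off-shell strings I: S-matrix and action}, arXiv:2211.08607.
\bibitem{BBH} G. Barnich, F. Brandt, M. Henneaux, \emph{Local BRST cohomology in gauge theories}, Phys. Rep. 338 (2000).
\bibitem{BrD} F. Brennecke, M. D\"utsch, \emph{Removal of violations of the master Ward identity in perturbative QFT}, Rev. Math. Phys. 20 (2008).
\bibitem{Br1} F. Brown, \emph{Polylogarithmes multiples uniformes en une variable}, C. R. Math. Acad. Sci. Paris 338 (2004).
\bibitem{Br2} F. Brown, \emph{Single-valued motivic periods and multiple zeta values}, Forum Math. Sigma 2 (2014), arXiv:1309.5309.
\bibitem{BD} F. Brown, C. Dupont, \emph{Single-valued integration and superstring amplitudes in genus zero}, Commun. Math. Phys. 382 (2021), arXiv:1910.01107.
\bibitem{BDF} R. Brunetti, M. D\"utsch, K. Fredenhagen, \emph{Perturbative algebraic quantum field theory and the renormalization groups}, Adv. Theor. Math. Phys. 13 (2009).
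\bibitem{BNY} R. Brustein, D. Nemeschansky, S. Yankielowicz, \emph{Beta functions and S-matrix in string theory}, Nucl. Phys. B 301 (1988).
\bibitem{CDDR} M. Carfora, C. Dappiaggi, N. Drago, P. Rinaldi, \emph{Ricci flow from the renormalization of nonlinear Sigma models in the framework of Euclidean algebraic quantum field theory}, Commun. Math. Phys. 374 (2020), arXiv:1809.07652.
\bibitem{Cohn} P. M. Cohn, \emph{On homomorphic images of special Jordan algebras}, Canad. J. Math. 6 (1954).
\bibitem{DZ} N. V. Dang, B. Zhang, \emph{Renormalization of Feynman amplitudes on manifolds by spectral zeta regularization and blow-ups}, J. Eur. Math. Soc. 23 (2021).
\bibitem{FR} K. Fredenhagen, K. Rejzner, \emph{Batalin--Vilkovisky formalism in perturbative algebraic quantum field theory}, Commun. Math. Phys. 317 (2013).
\bibitem{Fri} D. Friedan, \emph{Nonlinear models in $2+\varepsilon$ dimensions}, Ann. Phys. 163 (1985).
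\bibitem{GGI} K. Gimre, C. Guenther, J. Isenberg, \emph{A geometric introduction to the 2-loop renormalization group flow}, arXiv:1312.6049.
\bibitem{GW} R. Grady, B. Williams, \emph{Homotopy RG flow and the non-linear $\sigma$-model}, Contemp. Math. 718 (2018).
\bibitem{Gra} S. J. Graham, \emph{Three-loop $\beta$-function for the bosonic non-linear $\sigma$-model}, Phys. Lett. B 197 (1987).
\bibitem{Ham} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{HTZ} S. He, F. Teng, Y. Zhang, \emph{String correlators: recursive expansion, integration-by-parts and scattering equations}, JHEP 09 (2019) 085.
\bibitem{HW} S. Hollands, R. M. Wald, \emph{On the renormalization group in curved spacetime}, Commun. Math. Phys. 237 (2003).
\bibitem{HJLL} R. Huang, Q. Jin, Y. Li, Z.-F. Liu, \emph{Five-loop renormalization of the two-dimensional nonlinear sigma model}, arXiv:2612.12675.
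\bibitem{JJM} I. Jack, D. R. T. Jones, N. Mohammedi, \emph{A four-loop calculation of the metric $\beta$-function for the bosonic $\sigma$-model and the string effective action}, Nucl. Phys. B 322 (1989).
\bibitem{KS} I. Klebanov, L. Susskind, \emph{Renormalization group and string amplitudes}, Phys. Lett. B 200 (1988).
\bibitem{Ngu} T. Nguyen, \emph{Quantization of the nonlinear sigma model revisited}, J. Math. Phys. 57 (2016), arXiv:1408.4466.
\bibitem{Nik} N. M. Nikolov, \emph{Talk on anomalies in quantum field theory and cohomologies of configuration spaces}, arXiv:0907.3735.
\bibitem{SS} O. Schlotterer, O. Schnetz, \emph{Closed strings as single-valued open strings: a genus-zero derivation}, J. Phys. A 52 (2019), arXiv:1808.00713.
\bibitem{Sch} O. Schnetz, \emph{Graphical functions and single-valued multiple polylogarithms}, Commun. Number Theory Phys. 8 (2014).
\bibitem{Spe} E. R. Speer, \emph{Analytic renormalization}, J. Math. Phys. 9 (1968).
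\bibitem{Tse} A. A. Tseytlin, \emph{Sigma model approach to string theory}, arXiv:2602.10977.
\bibitem{VZ} P. Vanhove, F. Zerbini, \emph{Single-valued hyperlogarithms, correlation functions and closed string amplitudes}, arXiv:1812.03018.
\end{thebibliography}

\end{document}
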